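\documentclass[11pt]{article}
\usepackage{amssymb}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{hyperref}

\makeatletter \@addtoreset{equation}{section} \makeatother

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]

\newcommand{\Tr}{\mathrm{Tr}\,}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Pb}{\mathbf{P}}
\newcommand{\HS}{\mathrm{HS}}

\begin{document}

\title{Gaussian matrices with an arbitrary band structure: density of states}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study $n\times n$ Gaussian Hermitian matrices whose variances form an arbitrary symmetric doubly stochastic matrix $J$ with entries at most $1/W$. Assuming only that the effective length of a row of $J$ is at most $\exp(W^{c})$, we prove that the averaged density of states differs from the semicircle law by at most $W^{-c}$ at every energy with $W^{-c}\le|E|\le 2-W^{-c}$. The bound is uniform in $n$.
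\end{abstract}

\section{Introduction}\label{s:1}
Let $H$ be a Hermitian $n\times n$ matrix with centered jointly Gaussian entries and covariance
\begin{equation}\label{cov}
\E\{H_{ij}H_{lk}\}=\delta_{ik}\delta_{jl}J_{ij}.
\end{equation}
The variance profile $J$ is any symmetric matrix such that
\begin{equation}\label{J}
0\le J_{ij}\le W^{-1},\qquad \sum_jJ_{ij}=1,\qquad \sum_jJ_{ij}^{1/4}\le D .
\end{equation}
Here $W$ plays the role of the band width, and $D$ measures the effective length of a row. If each row has at most $N$ non-zero entries, one can take $D=N^{3/4}$. Put
\[
\bar g_n(z)=\E\{n^{-1}\Tr(z-H)^{-1}\},\qquad g_{sc}(z)=\int\frac{\rho_{sc}(\lambda)d\lambda}{z-\lambda},\qquad \rho_{sc}(\lambda)=\frac{\sqrt{(4-\lambda^2)_+}}{2\pi}.
\]
The radial part of the Gaussian vector $H$ is independent of its direction. Hence the averaged eigenvalue distribution has a smooth density $\bar\rho_n$ on $\mathbb R\setminus\{0\}$, and $\bar\rho_n(E)=\pi^{-1}\Im\bar g_n(E-i0)$.

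Weak convergence to the semicircle law for band matrices goes back to \cite{BMP}. For general profiles with $W\ge n^\delta$, the local law of \cite{EKYY} controls $\bar g_n(z)$ when $|\Im z|\gg W^{-1}$. Much less is known on the real axis. For the profile $J=(-W^2\Delta+1)^{-1}$, supersymmetry gives the pointwise semicircle law in dimension three \cite{DPS} and two \cite{DL}. In dimension one, M.~Shcherbina and T.~Shcherbina \cite{SS} proved for this profile that
\[
|\bar g_n(E-i0)-g_{sc}(E-i0)|\le C/W,\qquad n\ge CW\log W,\quad |E|\le4\sqrt2/3.
\]
Disertori, Lohmann and Sodin \cite{DLS} extended the result for the density to $|E|<2$, with error $O(W^{-2}+n^{-1})$. Wigner matrices are treated in \cite{MS}. More recently, Fan and Zou \cite{FZ} derived the pointwise law for real one-dimensional block band matrices from the local laws of \cite{YY,ER}; see also \cite{GR}.

These proofs use the structure of $J$: either $J^{-1}$ is a nearest neighbour operator, or $H$ contains mean-field diagonal blocks. Such blocks are also the source of the Wegner estimate in \cite{PSSS}. Our main result shows that no structure is needed.

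\begin{theorem}\label{t:0}
There are absolute constants $c_0>0$ and $W_0$ with the following property. Let $H$ satisfy (\ref{cov}) -- (\ref{J}) with any $n$, with $W\ge W_0$ and with $\log D\le W^{c_0}$. Then for $W^{-c_0}\le|E|\le2-W^{-c_0}$ and all $\varepsilon>0$
\[
|\bar g_n(E-i\varepsilon)-g_{sc}(E-i\varepsilon)|\le W^{-c_0}.
\]
In particular, $|\bar\rho_n(E)-\rho_{sc}(E)|\le W^{-c_0}$.
\end{theorem}

The theorem covers Gaussian weights on every $W$-regular graph, band matrices of any shape in any dimension and volume, and every doubly stochastic profile with $\max J_{ij}\le1/W$ and $\log n\le W^{c_0}$. The diagonal of $H$ may vanish. For the ensemble of \cite{SS} it applies to all $n$, with $W$ replaced by a multiple of $\min(W,n)$.

The point $E=0$ has to be excluded in this generality: the complete bipartite graph gives the chiral GUE, whose density vanishes there. The GUE shows that the error cannot be smaller than $W^{-1}$ in order. We expect $W^{-1}$ to be the true order at fixed $E$, but we do not prove this, and our exponent $c_0$ is small. For the special ensemble and the range of $n$ treated in \cite{SS,DLS}, the rates of those papers remain better.

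The proof has three steps. First we study $\psi=(E-H)^{-1}\phi$, where $\phi$ is a white noise and $E$ is real. An entropy inequality shows that the local mean square of $\psi$ is almost the same at the two ends of a typical bond. Next we differentiate this statement in the entries of $H$, and find that potentials placed around the two ends act on the resolvent in almost the same way. Finally, this closes the loop equations for a ratio of determinants, and we solve them.

Several ideas have predecessors. The Gaussian integral in Section \ref{s:3} is of the kind behind the hyperbolic model of \cite{SZ}, and (\ref{ward}) resembles the Ward identities of \cite{DSZ}. Entropy inequalities for eigenvectors were used in \cite{BS}. The conditioning in Section \ref{s:3} is that of \cite{El,EM}. The contraction argument in Theorem \ref{t:3} is in the spirit of \cite{FHS}. That loop equations can determine microscopic limits is the subject of \cite{BH}, and the role of the Cauchy law is explained in \cite{AW}.

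Section \ref{s:2} collects notation and estimates for one row of $H$. Section \ref{s:3} derives an integral identity and the flatness of $\psi$. Section \ref{s:4} analyses the resolvent near a bond, and Section \ref{s:5} proves Theorem \ref{t:0}. Section \ref{s:6} proves a determinant bound used in Section \ref{s:3}.

\section{Preliminaries}\label{s:2}
By conjugation we may work in the upper half-plane. Fix $E$ with $\kappa=\min(|E|,2-|E|)>0$, and put $m=g_{sc}(E+i0)$, $\nu=-\Im m>0$. Then $|m|=1$ and $m+\bar m=E$.

The letter $c$ denotes positive absolute constants. The letter $C$ denotes quantities bounded by $c^{-1}(\kappa^{-1}\log D)^{1/c}$. Since $D\ge W^{3/4}$, we have $\log W\le C$. We shall prove Theorem \ref{t:0} with the error $CW^{-c}$ and choose $c_0,W_0$ last. Thus any given $C$ may be assumed smaller than any given positive power of $W$.

An event is \emph{rare} if its probability is at most $CW^{-c}$. A random variable $X$ is \emph{negligible}, written $X\simeq0$, if $\{|X|>W^{-c}\}$ is rare for some $c$. It is \emph{tame} if $\{|X|>W^\epsilon\}$ is rare for every fixed $\epsilon>0$. Tame variables form an algebra, and negligible ones form an ideal in it. Only finitely many values of $\epsilon$ are needed in the end.

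We use two known facts. If $P$ is a polynomial of degree $k$ in a log-concave random vector, then \cite{CW}
\begin{equation}\label{CW}
\Pb\{|P|\le r\|P\|_{L^2}\}\le C_kr^{1/k}.
\end{equation}
Also, \cite[Theorem 2.8]{BBH} applied to $H$ gives
\begin{equation}\label{meso}
|\bar g_n(z)-g_{sc}(z)|\le W^{-1}(\Im z)^{-5}.
\end{equation}
Integrate (\ref{meso}) from $E+iW^{-1/5}$ to $E+i\infty$, and use that $|\det(E+i\eta-H)|$ increases with $\eta\geq0$. This yields
\begin{equation}\label{logdet}
n^{-1}\E\log|\det(E-H)|^2\le E^2/2-1+CW^{-1/5}.
\end{equation}

Let $J_x$ be the diagonal matrix with entries $J_{xa}$, and put $\|f\|_x^2=f^*J_xf$. Let $\phi$ be a standard complex Gaussian vector independent of $H$, and set
\[
G=(E-H)^{-1},\quad \psi=G\phi,\quad p_x=|\psi_x|^2,\quad \tau_x=1+\|\psi\|_x^2,\quad q_x=p_x/\tau_x .
\]
A superscript $(x)$ means that the row and column $x$ are removed; vectors and matrices are then extended by zero. We write $\E_x,\Pb_x$ for integration over the row $x$ and $\phi_x$.

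Let $h_x$ be the off-diagonal part of the column $x$. Take a standard complex Gaussian vector $\gamma$ with $\gamma_x=\bar\phi_x$ and $h_x=J_x^{1/2}\gamma$ off the site $x$. Put
\[
K_x=J_x^{1/2}G^{(x)}J_x^{1/2},\qquad u=(e_x+J_x^{1/2}\psi^{(x)})/\sqrt{\tau_x^{(x)}},\qquad \zeta_x=\gamma^*u,
\]
where $\tau_a^{(x)}=1+\|\psi^{(x)}\|_a^2$. Then $\|u\|=1$, and the Schur formula gives
\begin{align}
&\Delta_x:=1/G_{xx}=E-H_{xx}-\gamma^*K_x\gamma,\qquad \psi_x=\sqrt{\tau_x^{(x)}}\,\zeta_xG_{xx},\label{schur}\\
&\psi=\psi^{(x)}+\psi_x\Delta_x\,Ge_x,\qquad 1/q_x=\|\Delta_x\zeta_x^{-1}u+K_x\gamma\|^2+J_{xx}.\label{q}
\end{align}
Finally, set
\[
d_x^2=\E_x|\Delta_x|^2=|E-\Tr K_x|^2+\|K_x\|_\HS^2+J_{xx},\qquad X_x=\sum_{a,b}|(K_x)_{ab}|^{3/4}.
\]

\begin{lemma}\label{l:row}
(i) We have $\Pb_x\{|\Delta_x|\le r\}\le Cr/d_x$ and $\Pb_x\{q_x\ge(Cd_x^2)^{-1}\}\ge1/2$. This remains true if $E-H$ is replaced by $E+V-H$ with a deterministic diagonal $V$, $\Im V\ge0$.

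(ii) For $r\le1/2$ and $\delta\le1$,
\[
\Pb_x\{|\Delta_x|\le r,\ |\zeta_x|\le\delta\}\le C\delta r\log(1/r)\big(1+(\E_xq_x)^{1/2}\big).
\]

(iii) For $H$ and all its principal minors, $\E|(E+i\eta-H)^{-1}_{aa}|^{3/4}\le CD^2$ for $\eta\ge0$, and $\E|G_{ab}|^{3/4}\le CD^2$. Moreover, $\E X_x+\E q_x^{-3/8}\le CD^4$.
\end{lemma}

\textit{Proof.} (i) The real and imaginary parts of $\Delta_x$ are affine functions of independent exponential and Gaussian variables. So the first bound is (\ref{CW}) with $k=1$. The second follows from (\ref{q}).

(ii) Drop the index $x$ and write $\gamma=\bar\zeta u+\gamma_\perp$. Then $\Delta=\Delta_0-2\Re(\zeta\xi)-k|\zeta|^2$, where $\Delta_0=E-H_{xx}-\gamma_\perp^*K\gamma_\perp$, $\xi=u^*K\gamma_\perp$ and $k=u^*Ku$.

For real $a,k$ and complex $b$, the set $\{|w|\le1:|a-2\Re(wb)-k|w|^2|\le r\}$ has area at most $Cr/(|a|+|b|)$. Indeed, if $10|k|\ge|a|+|b|$, it lies in an annulus of area at most $2\pi r/|k|$. Otherwise either $5|b|\ge|a|+|b|$ and a directional derivative is at least $|b|$, or the function is at least $(|a|+|b|)/4$ in modulus. After rescaling, our probability is therefore at most
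\[
C\delta\,\E_x\min\{1,r/(|\Delta_0|+|\xi|)\}\le C\delta r\log(1/r)(1+1/\beta),\qquad \beta^2=\E_x(\Delta_0^2+|\xi|^2).
\]
Here we used $\Pb_x\{|\Delta_0|+|\xi|\le t\}\le Ct/\beta$, which holds as in (i). The component of $\Delta u+\zeta K\gamma$ along $u$ is $\Delta_0-\bar\zeta\bar\xi$. The orthogonal component of $K\gamma$ has mean square at most $\beta^2$, and $J_{xx}\le\beta^2$. Hence (\ref{q}) gives $\beta^{-2}\le C\E_xq_x$.

(iii) We use induction on the size of the minor. Since $J_{xa}|G^{(x)}_{aa}|\le d_x$,
\[
|E|\le d_x+d_x^{3/4}\sum_aJ_{xa}^{1/4}|G^{(x)}_{aa}|^{1/4},
\]
also at $E+i\eta$. If $M$ bounds the diagonal moments for smaller minors, (i) gives $\E|G_{xx}|^{3/4}\le C\E d_x^{-3/4}\le C(1+DM^{1/3})$. This closes with $M=(2CD)^{3/2}$. For the off-diagonal entries use $|G_{ab}|^2=|G_{aa}||G_{bb}-G^{(a)}_{bb}|$. The bound on $\E X_x$ follows from (\ref{J}). Finally, (\ref{q}) gives $\E_xq_x^{-3/8}\le Cd_x^{3/4}\le C(1+X_x)$. $\square$

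\section{Integral identity and flatness of $\psi$}\label{s:3}
In Sections \ref{s:3} -- \ref{s:5}, $(x,y)$ is a random pair with law $J_{xy}/n$, independent of $H$ and $\phi$. It is exchangeable, and $x$ is uniform. The symbol $\E$ includes the average over this pair.

\begin{theorem}\label{t:1}
We have $\E q_x\le C$, the variable $1/q_x$ is tame, and
\[
1/\tau_x\simeq0,\qquad \tau_y/\tau_x\simeq1,\qquad \sum_aJ_{xa}(p_a/\tau_x-\log W)_+\simeq0 .
\]
\end{theorem}

Introduce the matrices
\[
S_{ab}=\sqrt{q_a}\,J_{ab}\sqrt{q_b},\qquad P_{ab}=J_{ab}p_b/\tau_a .
\]
They are similar, and $P$ has row sums $1-1/\tau_a$. Thus $\|S\|<1$. The equation for $\psi$ and the Cauchy--Schwarz inequality give $\E q_a\le(n+1)/E^2<\infty$. We need the following bound, whose proof is deferred to Section \ref{s:6}.

\begin{proposition}\label{p:det}
$-\E\log\det(1-S)\le CnW^{-1}(1+\E q_x)$.
\end{proposition}

\textit{Proof of Theorem \ref{t:1}.} Given $H$, the vector $\psi$ has density $\pi^{-n}|\det(E-H)|^2e^{-\|(E-H)\psi\|^2}$. Now fix $\psi$ and average the exponential over $H$. By gauge invariance we may take $\psi_a>0$. The real and imaginary parts of $H\psi$ are then independent, and their covariances $\mathcal C_\pm$ satisfy $1+2\mathcal C_\pm=\tau^{1/2}(1\pm S)\tau^{1/2}$. Hence the average equals
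\[
\prod_a\tau_a^{-1}\,\det(1-S^2)^{-1/2}e^{-E^2\mathcal E},\qquad \mathcal E=\big(\sqrt q,(1+S)^{-1}\sqrt q\big).
\]
The map $p\mapsto q$ is injective, because $\tau=(1-J\,\mathrm{diag}\,q)^{-1}\mathbf 1$. Its Jacobian is $\prod_a\tau_a^{-1}\det(1-S)$. So for every probability density $\mathcal P$ on $\mathbb R_+^n$
\begin{equation}\label{id}
\E\Big\{\frac{\mathcal P(q)\det(1-S)\det(1-S^2)^{1/2}e^{E^2\mathcal E}}{|\det(E-H)|^2}\Big\}=\int_{\text{range of }q}\mathcal P(q)\,dq\le1 .
\end{equation}
Since $S$ has non-negative entries, $\det(1+S)\ge\det(1-S)$. Jensen's inequality, (\ref{logdet}) and Proposition \ref{p:det} now give
\begin{equation}\label{ent}
n^{-1}\E\{\log\mathcal P(q)+E^2\mathcal E\}\le E^2/2-1+CW^{-1/5}+CW^{-1}\E q_x .
\end{equation}
Take for $\mathcal P$ a product of exponential densities with rate $E^2/4$. As $\mathcal E\ge\frac12\sum_aq_a$, we get $\E q_x\le C$.

Next we condition on a noisy observation of $q$. Put
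\[
\Lambda=W^{1/12},\qquad \hat q_a=q_a1_{q_a\le\Lambda},\qquad \mathcal Z=\sqrt t\,\hat q+\mathfrak g,
\]
with an independent standard real Gaussian vector $\mathfrak g$. The matrix $\mathcal C_t=\mathrm{Cov}(\hat q|\mathcal Z)$ satisfies $\frac d{dt}\E\Tr\mathcal C_t=-\E\Tr\mathcal C_t^2$ \cite[Section 2.3]{EM}. So we can fix $t\le W^{-1/3}$ with $\E\Tr\mathcal C_t^2\le n\Lambda^2W^{1/3}$. Since $\|J\|_\HS^2\le n/W$,
\begin{equation}\label{pin}
\E|(\mathcal C_t)_{xy}|\le\Lambda W^{-1/3}=\Lambda^{-3}.
\end{equation}
Under the weight $\exp(-\sqrt t\,(\hat q,\mathfrak g)-t\|\hat q\|^2/2)$ the vector $\mathcal Z$ is independent of $(H,\phi)$. Inserting this weight in (\ref{id}), we see that $\mathcal P$ in (\ref{ent}) may depend on $\mathcal Z$, at the extra cost $t\Lambda^2/2\le1/\Lambda$.

Let $r_a=\max\{\E(\hat q_a|\mathcal Z)^{1/2},1/\Lambda\}$ and $\beta_a=r_a-1$. For any real vector $f$,
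\[
(f,Jf)\le\sum_af_a^2/q_a,\qquad \mathcal E\ge\sum_a(2f_a-f_a^2/q_a)-(f,Jf).
\]
Take $f_a=\hat q_av_a/r_a^2$, where $0\le v_a\le r_a$ depends only on $\mathcal Z$. Then $v_a-1/\Lambda\le\E(f_a|\mathcal Z)\le v_a$, and (\ref{pin}) yields
\begin{equation}\label{v}
\E v_xv_y\le\E\frac{v_x^2}{r_x^2}+\frac C\Lambda,\qquad \frac{\E\mathcal E}n\ge\E\Big\{2v_x-\frac{v_x^2}{r_x^2}-v_xv_y\Big\}-\frac C\Lambda.
\end{equation}
Denote
\[
I_1=2\E(\beta_x-\log r_x),\qquad I_2=\E\beta_x\beta_y,\qquad I_3=1-\E r_xr_y .
\]
The choice $v=r$ in (\ref{v}) gives $I_3\ge-C/\Lambda$. The choice $v=\beta_+$ gives
\[
I_2\le\E(\beta_x)_+(\beta_y)_++\E(\beta_x)_-^2\le\E\frac{\beta_x^2}{\max(1,r_x)^2}+\frac C\Lambda\le I_1+\frac C\Lambda .
\]
Also $I_2\ge-I_1$, because $r_xr_y\ge1+\log r_x+\log r_y$. The choice $v=r/2$ gives
\[
n^{-1}\E\mathcal E\ge\tfrac12+\tfrac12\E\beta_x-\tfrac14I_2-C/\Lambda.
\]

For $\Lambda^{-1}\le\delta\le1$ put $\varphi(s)=1_{s\le\delta}+\frac12(s-\log\Lambda)_+$. Let $\mathcal P$ be the product of the densities proportional to
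\[
r_a^{-2}\exp\{\varphi(q/r_a^2)-q/r_a^2\}1_{q\le\Lambda}+q^{-2}1_{q>\Lambda}.
\]
Each of these has integral at most $1+4\delta$. Using $\E q_x\le C$ for the region $q>\Lambda$, we find
\[
n^{-1}\E\log\mathcal P(q)\ge-1-2\E\log r_x+I_4-C\delta,\qquad I_4=\E\varphi(q_x/r_x^2)1_{q_x\le\Lambda}.
\]
Substitute the last two lower bounds into (\ref{ent}), and use $2\E\beta_x=-I_2-I_3$. The result is
\[
I_1+(1-E^2/2)I_2+(1-E^2/4)I_3+I_4\le C\delta .
\]
Since $|1-E^2/2|\le1-1/C$, it follows that $I_1+I_4\le C\delta$. With $\delta=1/\Lambda$ and $r_x\le\sqrt\Lambda$ this gives
\begin{equation}\label{r}
\E|r_x^2-1|+\E(\hat q_x-4\log\Lambda)_+\le C\Lambda^{-1/2}.
\end{equation}
With general $\delta$ it gives $\Pb\{q_x\le\delta/4\}\le C\delta$. So $1/q_x$ is tame.

Finally, put $\varrho=\tau_y/\tau_x$. Multiply $\tau_x=1+\sum_aJ_{xa}q_a\tau_a$ by $\hat q_x/\tau_x$, average, and symmetrize in $x,y$:
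\begin{equation}\label{ward}
\E\frac{\hat q_x}{\tau_x}+\E\,\hat q_x(q_y-\hat q_y)\varrho+\E\,\hat q_x\hat q_y\frac{(\varrho-1)^2}{2\varrho}=\E\hat q_x-\E\hat q_x\hat q_y .
\end{equation}
By (\ref{pin}) and (\ref{r}) the right side is at most $C\Lambda^{-1/2}$. All terms on the left are non-negative, so $1/\tau_x\simeq0$ and $\varrho\simeq1$. For the last assertion use
\[
(q_y\varrho-\log W)_+\le(q_y-\hat q_y)\varrho+4\hat q_y(\varrho-1)^2/\varrho+2(\hat q_y-4\log\Lambda)_+ ,
\]
multiply by $\min(1,\hat q_x)$, and apply (\ref{r}) -- (\ref{ward}). $\square$

\section{Analysis of the resolvent near a bond}\label{s:4}
A \emph{child} of a vertex $j$ is a new independent vertex with law $(J_{ja})_a$. We call $x$, $y$ and a bounded number of their descendants \emph{sampled}. Every parent--child pair has the law of $(x,y)$. Put $\Psi=\psi/\sqrt{\tau_x}$. By Theorem \ref{t:1}, for sampled $j$ we have $\tau_j/\tau_x\simeq1$ and $\|\Psi\|_j\simeq1$, and $\Psi_j$, $1/\Psi_j$ are tame.

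Let $k$ be sampled and let $h'$ be an independent copy of $h_k$. For a function $F$ of $H$, denote by $F',F''$ the derivatives at $t=0$ along $h_k\to h_k\cos t+h'\sin t$.

\begin{lemma}\label{l:der}
Let $F$ be a vector polynomial in $h_k,\bar h_k$ divided by a scalar one, both of bounded degree. The coefficients may depend on $\phi$, the other entries of $H$ and the sampled vertices. For any seminorm depending only on the sampled vertices, $\|F'\|+\|F''\|$ is at most a tame multiple of $\|F\|$.
\end{lemma}

\textit{Proof.} The law of $(h_k,h')$ is invariant under rotations, so we may replace $t=0$ by a uniform angle. Let $P(t)$ be a vector trigonometric polynomial of bounded degree. Bernstein's inequality gives $\|P'\|+\|P''\|\le C\max\|P\|$. The Remez inequality, applied to a linear functional that attains this maximum, gives $\|P(t)\|\ge\delta\max\|P\|$ outside a set of measure $C\delta^c$. Apply both facts to the numerator and the denominator. $\square$

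\medskip
Call a random function $f_a$ \emph{spread at $j$} if $\sum_aJ_{ja}|f_a|$ is tame and, for every $\epsilon>0$,
\[
\max\Big\{\sum_{a\in\mathcal A}J_{ja}|f_a|:\ \sum_{a\in\mathcal A}J_{ja}\le W^{-\epsilon}\Big\}\simeq0 .
\]
This property is preserved by sums, tame multiples and domination. We shall use it through the following \emph{summation rule}, a consequence of Markov's inequality. If $f$ is spread at $j$ and $f_w\simeq0$ for a new child $w$ of $j$, then $\sum_aJ_{ja}|f_a|\simeq0$. The same holds for a function of two indices that is dominated by a product of spread functions.

\begin{lemma}\label{l:spread}
For sampled $j,k$ the entry $G_{jk}$ is tame. The functions $|\Psi_a|^2$, $|G_{ak}|^2$, $(GJ_kG)_{aa}$ and $G_{aa}$ are spread at $j$.
\end{lemma}

\textit{Proof.} For $|\Psi_a|^2$ this is Theorem \ref{t:1}. Next, $\psi'=\psi_kGh'+(h'^*\psi)Ge_k$. Replacing $h'$ by $ih'$ separates the two terms. Given $(H,\phi)$ and the vertices, $h'^*\Psi$ is Gaussian with variance $\simeq1$. So Lemma \ref{l:der} shows that $\|Ge_k\|+\|Gh'\|$ is at most a tame multiple of $\|\Psi\|$, for any admissible seminorm. Apply this to $|f_j|$, to $\|f\|_j$, and to the maximum of $\|1_{\mathcal A}f\|_j$ over the sets $\mathcal A$ above. By (\ref{CW}) we may replace $|(Gh')_a|^2$ by its mean over $h'$, which is $(GJ_kG)_{aa}-J_{kk}|G_{ak}|^2$. This proves everything except the claim about $G_{aa}$.

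For that claim we may take $j=x$. Put $\Theta_a=(\tau_x^{(a)}/\tau_a^{(a)})^{1/2}$, which does not depend on the row $a$ or on $\phi_a$. By (\ref{schur}), (\ref{q}) and the triangle inequality,
\begin{equation}\label{tri}
\big|\,|G_{aa}|/|\Psi_a|-\Theta_a/|\zeta_a|\,\big|\le\|Ge_a\|_x .
\end{equation}
In particular $\Theta_y$ is tame. Fix $\lambda=W^{\epsilon'}$ and let $\mathcal B=\{a:\Theta_a>\lambda\text{ or }|\zeta_a|<1/\lambda\}$. By Lemma \ref{l:row}(i),(ii),
\[
\E\sum_{a\in\mathcal B}\min(1,J_{xa}|G_{aa}|)\le C\,\E\big\{\log^2(2/J_{xy})\big(1+(\E_yq_y)^{1/2}\big)\big(1_{\Theta_y>\lambda}+\lambda^{-1}\big)\big\}.
\]
This is at most $CW^{-c}$ by H\"older's inequality, since $\E J_{xy}^{-3/4}\le D$ and $\E q_y\le C$. Hence $\sum_{a\in\mathcal B}J_{xa}|G_{aa}|\simeq0$. On the other hand, (\ref{tri}) gives for every set $\mathcal A$
\[
\sum_{a\in\mathcal A\setminus\mathcal B}J_{xa}|G_{aa}|\le\lambda^2\Big(\sum_{a\in\mathcal A}J_{xa}\Big)^{1/2}+\|1_{\mathcal A}\Psi\|_x\|J_x^{1/2}GJ_x^{1/2}\|_\HS .
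\]
As $\epsilon'$ is arbitrary, the claim follows. $\square$

\medskip
Put $Q=J_x-J_y$. Let $\partial$ be the derivative at $\lambda=0$ when $E-H$ is replaced by $E+\lambda Q-H$. Thus $\partial G=-GQG$ and $\partial\psi=-GQ\psi$. We write $\partial\Psi$ for $\partial\psi/\sqrt{\tau_x}$.

\begin{theorem}\label{t:2}
Let $\mu=J_x+J_y+e_ye_y^*$. Then $\|\mu^{1/2}\partial\Psi\|$, $\|\mu^{1/2}\partial G\,\mu^{1/2}\|_\HS$, $\Tr J_x\partial G$ and $\Tr J_y\partial G$ are negligible.
\end{theorem}

\textit{Proof.} Put $N_a=(G(J_x+J_y)G)_{aa}$. Then $|\partial G_{ab}|^2\le N_aN_b$, and $|\partial\Psi_a|^2$ is at most a tame multiple of $N_a$. So Lemma \ref{l:spread} justifies every use of the summation rule below. It also shows that
\[
\alpha_j=\frac{\partial\psi_j}{\psi_j},\qquad \Xi_{jk}=\bar\Xi_{kj}=\tau_x\,\partial\Big(\frac{G_{jk}}{\psi_j\bar\psi_k}\Big)
\]
are tame for sampled $j,k$. By definition,
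\begin{equation}\label{dG}
\partial G_{jk}=(\alpha_j+\bar\alpha_k)G_{jk}+\Xi_{jk}\Psi_j\bar\Psi_k .
\end{equation}

\emph{Step 1: differentiation.} Let $\partial_{bk}=\partial/\partial H_{bk}$, which commutes with $\partial$. Suppose that $F$ is as in Lemma \ref{l:der} and $F/\tau_x\simeq0$. Given everything except $h'$, the Gaussian variable $F'$ has variance $\sum_{b\ne k}J_{kb}(|\partial_{bk}F|^2+|\partial_{kb}F|^2)$. Therefore
\[
\partial_{bk}F/\tau_x\simeq0,\qquad \partial_{kb}F/\tau_x\simeq0\qquad\text{for a new child $b$ of }k.
\]
We start from $F=\partial(\phi^*G\phi)=\tau_y-\tau_x$. Since $\partial_{ja}(\phi^*G\phi)=\bar\psi_j\psi_a$, we get
\begin{equation}\label{al}
\alpha_a+\bar\alpha_j\simeq0\qquad\text{for a child $a$ of }j .
\end{equation}
Now let $j,a$ be any sampled vertices with $\alpha_a+\bar\alpha_j\simeq0$, and take $F=\partial(\bar\psi_j\psi_a)$. We have $\partial_{bk}(\bar\psi_j\psi_a)=\bar\psi_jG_{ab}\psi_k+\bar\psi_bG_{kj}\psi_a$. Dividing by $\bar\psi_j\psi_a\bar\psi_b\psi_k$, we obtain for any sampled $k$ and a new child $b$ of $k$
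\begin{equation}\label{Xi}
\Xi_{ab}+\Xi_{kj}\simeq0,\qquad \Xi_{ak}+\Xi_{bj}\simeq0 .
\end{equation}

\emph{Step 2: $\Re\alpha_x\simeq0$.} Put $\sigma=2\Re\alpha_x$, $\xi=\Xi_{xx}$ and $Y=\Tr J_xG$. Let $w,w'$ be children of $x$, and let $b$ be a child of $w'$. By (\ref{Xi}), $\Xi_{ww'}\simeq-\xi$ and $\Xi_{ww'}\simeq-\Xi_{bx}\simeq\Xi_{w'w'}$. Hence $\Xi_{ww}\simeq-\xi$. Now (\ref{dG}), (\ref{al}) and the summation rule give
\begin{equation}\label{four}
\partial p_x=\sigma p_x,\quad \partial G_{xx}=\sigma G_{xx}+\xi q_x,\quad \partial\tau_x/\tau_x\simeq-\sigma,\quad \partial Y\simeq-\sigma Y-\xi .
\end{equation}
Apply Lemma \ref{l:der} with $k=x$ to the second derivative of $\partial(\phi^*G\phi)$. This derivative is a quadratic polynomial in $h'$, so by (\ref{CW}) its mean over $h'$, divided by $\tau_x$, is negligible. The mean of $\frac12(\phi^*G\phi)''$ equals
\[
p_x(Y-J_{xx}G_{xx})+G_{xx}(\tau_x-1-J_{xx}p_x)-\Re(\bar\psi_xh_x^*\psi),
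\]
and $h_x^*\psi=(E+\lambda Q_{xx}-H_{xx})\psi_x-\phi_x$. The quantities $J_{xx}$, $Q_{xx}$, $H_{xx}$, $1/\tau_x$ and $\phi_x/\sqrt{\tau_x}$ are negligible. Therefore
\[
\tau_x^{-1}\partial\{p_x(Y-E)+G_{xx}\tau_x\}\simeq0 .
\]
By (\ref{four}) the left side is $\simeq-\sigma Eq_x$. Since $|E|\ge1/C$, we get $\sigma\simeq0$.

\emph{Step 3: the remaining terms.} By symmetry and (\ref{al}), $\alpha\simeq i\theta_x$ at $x$ and its descendants, and $\alpha\simeq i\theta_y$ at $y$ and its descendants, with real $\theta_x,\theta_y$. So (\ref{Xi}) now also holds with $a=j$, for every sampled $j$. Let $j,k\in\{x,y\}$, and let $a,b$ be children of $j,k$ respectively. The new relations give $\Xi_{jb}\simeq-\bar\Xi_{jk}$ and $\Xi_{ab}\simeq-\bar\Xi_{jb}$. The old ones give $\Xi_{ab}\simeq-\bar\Xi_{jk}$. Hence
\begin{equation}\label{Xi2}
\Re\Xi_{jk}\simeq0,\qquad \Xi_{ab}\simeq\Xi_{jb}\simeq\Xi_{jk}.
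\end{equation}
In particular $\Xi_{xx}\simeq\Xi_{yy}\simeq0$.

Put $f_j=GJ_j\Psi$. Then $\partial\Psi=f_y-f_x$, and $\|f_y-f_x-i\theta_j\Psi\|_j\simeq0$ for $j=x,y$. Pairing with $J_j\Psi$ and taking imaginary parts gives $\theta_x\simeq\Im\Psi^*J_xGJ_y\Psi\simeq\theta_y$. So (\ref{dG}) and (\ref{Xi2}) yield $-f_j^*Qf_k=\Psi^*J_j\partial G\,J_k\Psi\simeq\Xi_{jk}$. Consequently
\[
-\Xi_{xy}\simeq f_x^*Q(f_y-f_x)\simeq i\theta_xf_x^*Q\Psi=-i\theta_x\Psi^*J_x\partial\Psi\simeq\theta_x^2 .
\]
As $\Re\Xi_{xy}\simeq0$, both $\theta_x$ and $\Xi_{xy}$ are negligible. Thus $\partial\Psi$ and $\partial G$ are negligible at $x$, $y$ and their children. The summation rule completes the proof. $\square$

\medskip
We now add a complex potential around a vertex. For $\Im\omega>0$ put
\begin{align*}
&G_j(\omega)=(E+\omega J_j-H)^{-1},\qquad Y_j(\omega)=\Tr J_jG_j(\omega),\qquad \Gamma_j(\omega)=G_j(\omega)_{jj},\\
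&R_j(\omega)=\frac{\det(E+\bar\omega J_j-H)}{\det(E+\omega J_j-H)},\qquad q_{ja}(\omega)=\frac{|(G_j(\omega)\phi)_a|^2}{1+\|G_j(\omega)\phi\|_j^2}.
\end{align*}
Let $Z=\Tr QG$ and $\Omega_T=\{\omega:|\omega|\le T,\ \Im\omega\ge1/T\}$.

\begin{lemma}\label{l:comp}
There is a negligible $\mathfrak n\ge0$ such that for all $T\ge2$ and $\omega\in\Omega_T$
\[
|G_x(\omega)_{yy}-\Gamma_y|+|q_{xy}-q_{yy}|+|Y_x-Y_y-Z|\le T^{1/c}\mathfrak n,\qquad |R_x-R_y|\le T^{1/c}(\mathfrak n+|Z|).
\]
Moreover, let $\Lambda=W^\epsilon$ with a sufficiently small $\epsilon$, and let $[\,\cdot\,]$ be the radial retraction onto the disc of radius $\Lambda$. There is $\epsilon'>0$ such that, uniformly in $\omega\in\Omega_{W^{\epsilon'}}$,
\begin{equation}\label{av}
Y_x(\omega)\simeq\sum_aJ_{xa}[\Gamma_a(\omega)],\qquad \E f\min(q_{yy}(\omega),\Lambda^2)\le\E f+CW^{-c}
\end{equation}
for every function $0\le f\le1$ of $(x,H)$.
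\end{lemma}

\textit{Proof.} Let $V=\omega(J_y+\lambda Q)$ with $0\le\lambda\le1$. Then
\[
G_V:=(E+V-H)^{-1}=G-G\mathcal TG,\qquad \mathcal T=(1+VG)^{-1}V=V-VG\mathcal T .
\]
For Hermitian $\mathcal K$ we have $\|(1+\omega\mathcal K)^{-1}\|\le|\omega|/\Im\omega$. Hence $\|\mu^{-1/2}\mathcal T\mu^{-1/2}\|\le T^3$. With $\psi_V=G_V\phi$,
\begin{align*}
&\tfrac d{d\lambda}G_V=\omega(1-G\mathcal T)\,\partial G\,(1-\mathcal TG),\qquad \tfrac d{d\lambda}\psi_V=\omega(1-G\mathcal T)(\partial\psi-\partial G\,\mathcal T\psi),\\
&\Tr QG_V=Z+\Tr\mathcal T\partial G,\qquad \tfrac d{d\lambda}\log\det(E+V-H)=\omega\Tr QG_V,\\
&\psi_V^*Q\psi_V=\tau_x-\tau_y+2\Re\,(\partial\psi)^*\mathcal T\psi-(\mathcal T\psi)^*\partial G\,\mathcal T\psi .
\end{align*}
The norm $\|\mu^{1/2}G\mu^{1/2}\|_\HS$ is tame. Each trace containing $\partial G$ either is a multiple of $\Tr J_j\partial G$, or contains a second Hilbert--Schmidt factor. Also $\|G_j(\omega)\phi\|_j\ge\|\psi\|_j/(1+T\|J_j^{1/2}GJ_j^{1/2}\|)$. The first two bounds now follow from Theorem \ref{t:2} by integration in $\lambda$.

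Next, $|G_x(\omega)_{aa}|\le T^3(|G_{aa}|+(GJ_xG)_{aa})$, and the function in brackets is spread at $x$. So $Y_x\simeq\sum_aJ_{xa}[G_x(\omega)_{aa}]$ if $\epsilon'$ is small in terms of $\epsilon$. For small $\epsilon,\epsilon'$ we have $\E\min(\Lambda^2,T^{1/c}\mathfrak n)\le CW^{-c}$ when $T= W^{\epsilon'}$. Together with $\sum_aJ_{xa}q_{xa}\le1$, this proves (\ref{av}). $\square$

\medskip
We shall need the Schur formula at $\omega=iT$. Put $K=K_j(1+iTK_j)^{-1}$ and $\Sigma_j=\Tr K$. Then
\begin{equation}\label{iT}
\Delta:=1/\Gamma_j=E+iTJ_{jj}-H_{jj}-\gamma^*K\gamma,\qquad \Im\Delta=T(J_{jj}+\|K\gamma\|^2),
\end{equation}
and $T\|K\|_\HS^2=-\Im\Sigma_j$. Since $Y_j=\Sigma_j+\Gamma_j(J_{jj}+\gamma^*K^2\gamma)$, we also have
\begin{equation}\label{YS}
|Y_j(iT)-\Sigma_j|\le1/T .
\end{equation}

\begin{theorem}\label{t:3}
We have $Z\simeq0$. Also $Y_x(iT)\simeq m$ whenever $T$ is a fixed, sufficiently small positive power of $W$.
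\end{theorem}

\textit{Proof.} Fix $\Lambda$ as in Lemma \ref{l:comp}, and let $T\le\min(\Lambda,W^{\epsilon'},W^{1/4})$. All quantities are taken at $\omega=iT$, and $o$ denotes errors bounded by $CW^{-c}$. Use (\ref{iT}) with $j=y$, and put $z_y=E-\Sigma_y$, $d^2=\E_y|\Delta|^2$. By Lemma \ref{l:row}(i) and (\ref{av}), $\E\min(d^{-2},\Lambda^2)\le C$. Define
\[
m_y=1/z_y\quad\text{if }|z_y|\ge T^{-1/2},\qquad m_y=0\quad\text{otherwise}.
\]
In the second case $d\le4T^{-1/2}$. So this case is rare, and in it Lemma \ref{l:row}(i) gives $\E_y|[\Gamma_y]|\le CT^{-1/2}\min(d^{-2},\Lambda^2)$.

In the first case $\|K\|_\HS\le T^{-1/4}|z_y|$ and $d\le2|z_y|$. Hence $\E|m_y|^2\le C$. By Gaussian hypercontractivity, outside an event of $\Pb_y$-probability $Ce^{-T^c}$ we have $|\Delta-z_y|\le T^{-1/8}|z_y|$ and $|\zeta|\le T^{1/8}$. Here $\zeta$ is the variable $\zeta_y$ for the perturbed matrix. Then (\ref{q}) and (\ref{iT}) give
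\[
q_{yy}^{-1/2}\le|\Delta|/|\zeta|+(|\Delta|/T)^{1/2},\qquad q_{yy}\ge(1-CT^{-1/8})|\zeta|^2|m_y|^2 .
\]
Together the two cases show that $\E|[\Gamma_y]-m_y|=o$.

Setting the row and column $y$ of $H$ to zero changes $J_x^{1/2}GJ_x^{1/2}$ by rank at most two. By interlacing it changes $Y_x$ by at most $2\pi/T$. Hence (\ref{av}) yields, for bounded Lipschitz $f\ge0$,
\begin{equation}\label{qve}
Y_x\simeq\sum_aJ_{xa}m_a,\qquad \E f(Y_x)|m_y|^2\le\E f(Y_x)+o .
\end{equation}
For $f=\min(1,(|Y_x|-2)_+)$ this gives $2\E f\le\E f|m_y|+o\le\E f+o$. So $|Y_x|\le3$ outside a rare event.

Let $\delta_j$ be the retraction of $Y_j-m$ onto the disc of radius $4$. When $m_y\ne0$ we have $m_y-m=mm_y(\Sigma_y-m)$. By (\ref{YS}) and (\ref{qve}),
\[
\E|\delta_x|^2=\E\,\bar\delta_xmm_y\delta_y+o,\qquad \E|m_y|^2|\delta_x|^2\le\E|\delta_x|^2+o .
\]
Since $\E|\delta_y|^2=\E|\delta_x|^2$, we conclude that $\E|\bar m\bar m_y\delta_x-\delta_y|^2=o$. As $\bar z_y\simeq m-\bar\delta_y$, this means
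\[
\delta_x\simeq m^2\delta_y-m|\delta_y|^2,\qquad\text{and by symmetry}\qquad\delta_y\simeq m^2\delta_x-m|\delta_x|^2 .
\]
Thus $(1-m^4)\delta_x\simeq-m(|\delta_y|^2+m^2|\delta_x|^2)$. The modulus of the right side is symmetric in $x,y$, and $|1-m^4|\ge1/C$. So $|\delta_x|\simeq|\delta_y|$, and then $2\nu\delta_x\simeq i|\delta_x|^2$. The two solutions of this equation correspond to $Y_x=m$ and $Y_x=\bar m$. The second is excluded by $\Im Y_x\le0$. Hence $Y_x\simeq m\simeq Y_y$, and Lemma \ref{l:comp} gives $Z\simeq0$. $\square$

\section{Proof of Theorem \ref{t:0}}\label{s:5}
Choose positive powers $\Lambda$, $T$, $L$ of $W$, in this order, each exponent being sufficiently small in terms of the preceding estimates. Let $0\le\chi_0\le1$ be a $C$-Lipschitz function that equals $1$ within distance $\nu/4$ of $m$ and vanishes at distance $\nu/2$ and beyond. Put
\[
\chi=\chi_0(\Sigma_x),\qquad \tilde\chi_j=\chi_0(Y_j(iT)).
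\]
Then $\chi$ does not depend on the row $x$, and $\chi=1$ outside a rare event. For $\omega=s+it$ with $t>0$ define
\[
F=\E\chi R_x,\qquad A=\E\chi R_x\Gamma_x,\qquad B=\E\chi R_x\bar\Gamma_x,\qquad F_1=\E\chi R^{(x)},
\]
where $R^{(x)}=R_x\bar\Gamma_x/\Gamma_x=\det(1+\bar\omega K_x)/\det(1+\omega K_x)$. Note that $|F|,|F_1|\le1$.

\begin{lemma}\label{l:swap}
On $\Omega_L$ we have $|A+\partial_\omega F|+|B-\partial_{\bar\omega}F|\le CW^{-c}$.
\end{lemma}

\textit{Proof.} We have $\partial_\omega F=-\E\chi R_xY_x$ and $\partial_{\bar\omega}F=\E\chi R_x\bar Y_x$. If $\chi+\tilde\chi_x>0$, then $|\Sigma_x-m|\le2\nu/3$. On this event $T\|K\gamma\|^2$ in (\ref{iT}) is a sum of independent exponential variables with weights at most $1/T$ and total weight at least $\nu/3$. Its Laplace transform at $\lambda$ is at most $(1+\lambda/T)^{-T\nu/3}$, so $\E_x|\Gamma_x(iT)|^8\le C$. Both $Y_x$ and $\Gamma_x$ map the upper half-plane to the lower one. The Schwarz--Pick lemma therefore gives, on the same event,
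\begin{equation}\label{mom}
|Y_x(\omega)|+\big(\E_x|\Gamma_x(\omega)|^8\big)^{1/8}\le CTL,\qquad\omega\in\Omega_L .
\end{equation}
By (\ref{YS}), $|\chi-\tilde\chi_x|\le C/T$, and the difference vanishes outside a rare event. So replacing $\chi$ by $\tilde\chi_x$ in $A$, $B$, $\partial_\omega F$ or $\partial_{\bar\omega}F$ costs $CLW^{-c}$, where $c$ does not depend on $L$.

By Lemma \ref{l:comp} and $Z\simeq0$, we have $\Lambda^2\E(|\tilde\chi_x-\tilde\chi_y|+|R_x-R_y|)\le CW^{-c}$. In particular $\E\tilde\chi_x|[\Gamma_y]|^2\le C(TL)^2$. Using (\ref{av}) and (\ref{mom}), we find that the four numbers
\[
\E\tilde\chi_xR_xY_x,\qquad \E\tilde\chi_xR_x[\Gamma_y],\qquad \E\tilde\chi_yR_y[\Gamma_y],\qquad \E\tilde\chi_yR_y\Gamma_y
\]
differ by at most $C(TL)^2W^{-c}$, where $c$ depends only on the exponent of $\Lambda$. The last one equals $\E\tilde\chi_xR_x\Gamma_x$. The same argument applies to $\bar Y$ and $\bar\Gamma$. $\square$

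\medskip
For a distribution $U$ on the half-plane, write $U\approx0$ if there are absolute $c,k$ such that $|\langle U,\varphi\rangle|\le CW^{-c}\|\varphi\|_{C^k}$ for all smooth $\varphi$ supported in $\Omega_{W^c}$. After decreasing $c$ and increasing $k$, this relation is preserved by differentiation and by multiplication by $t^{\pm1}$ and $e^{iEt}$.

\begin{lemma}\label{l:pde}
$F_1\approx e^{-2imt}$.
\end{lemma}

\textit{Proof.} Write $G=G_x(\omega)$, and start from $(E+\omega J_{xx})\Gamma_x-1=\sum_aH_{xa}G_{ax}$ and its conjugate. Multiply by $\chi R_x$ or $\chi R^{(x)}$ and integrate by parts in the row $x$, which is justified by (\ref{mom}). We use
\[
\partial_{ax}R_x=R_x(G-G^*)_{xa},\qquad \partial_\omega\Gamma_x=-(GJ_xG)_{xx},\qquad (G^*J_xG)_{xx}=\frac{\bar\Gamma_x-\Gamma_x}{2it}.
\]
Dropping the small terms containing $J_{xx}$, we obtain
\begin{equation}\label{loop}
EA-F\approx-\partial_\omega A-\frac{B-A}{2it},\qquad EB-F\approx\partial_{\bar\omega}B+\frac{B-A}{2it},\qquad F_1\approx EB+\partial_\omega B .
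\end{equation}
By Lemma \ref{l:swap} the first two relations become
\begin{equation}\label{pde}
(\partial_\omega^2+E\partial_\omega+1)F\approx\frac{\partial_sF}{2it},\qquad (\partial_{\bar\omega}^2-E\partial_{\bar\omega}+1)F\approx-\frac{\partial_sF}{2it}.
\end{equation}
Below, $\varphi$ is a test function supported in $\Omega_\ell$, where $\ell$ is a sufficiently small power of $W$. It is chosen anew in each of the three steps.

First, the difference of the equations (\ref{pde}) is $\partial_t(t^{-1}e^{iEt}\partial_sF)\approx0$. Put $\tilde\varphi(s)=\int te^{-iEt}\varphi\,dt$, and let $\theta(t)\ge0$ be a bump of integral one on $[\ell^4,2\ell^4]$. Then $te^{-iEt}\varphi-\tilde\varphi\theta$ is the $t$-derivative of a test function of size polynomial in $\ell$. So, up to an admissible error, $\langle\partial_sF,\varphi\rangle$ equals $\langle t^{-1}e^{iEt}\partial_sF,\tilde\varphi\theta\rangle$. Since $|F|\le1$, this is at most $C\ell^{-1}\|\varphi\|_{C^1}$. Thus $\partial_sF\approx0$.

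Second, (\ref{pde}) now reads $(\partial_t+2i\bar m)(\partial_t+2im)F\approx0$. The function
\[
\Phi(s,t)=-\int_0^te^{2i\bar m(t-t')}\varphi(s,t')\,dt'
\]
solves $(-\partial_t+2i\bar m)\Phi=\varphi$ and decays like $e^{-2\nu(t-\ell)}$ for $t>\ell$. Cut it off at $t\asymp2\ell$ and use $|F|\le1$ to bound the error. This gives $(\partial_t+2im)F\approx0$.

Third, put $F^\circ=F-e^{-2imt}$. Both $\partial_s$ and $\partial_t+2im$ annihilate $F^\circ$ in the sense of $\approx$. Let $\delta=W^{-\epsilon}$ with a small $\epsilon$. Take a product bump $\theta=\theta_1(s)\theta_2(t)$ on $[0,\delta]\times[\delta,2\delta]$ with
\[
\int\theta_1=1,\qquad \int\theta e^{-2imt}=\int\varphi e^{-2imt},\qquad \|\theta\|_{L^1}\le C\|\varphi\|_{L^1}.
\]
Integrating first in $s$ and then in $t$, we can write $\varphi-\theta=\partial_s\Phi_1+(-\partial_t+2im)\Phi_2$ with test functions of size polynomial in $\ell/\delta$. Here $\Phi_2=\theta_1(s)\int_t^\infty e^{2im(t-t')}(\int\varphi\,ds-\theta_2)(t')\,dt'$. So we may replace $\varphi$ by $\theta$. The trace and the Hilbert--Schmidt norm of $J_x^{1/2}(E-H)^{-1}J_x^{1/2}$ are tame. Hence $R_x\simeq1$ and $|F^\circ|\le CW^{-c}$ on the support of $\theta$. Choosing $\ell$ after $\delta$, we get $F\approx e^{-2imt}$.

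Finally, $B\approx mF$, and the last relation of (\ref{loop}) gives $F_1\approx m(E-m)F=F$. $\square$

\medskip
\textit{Proof of Theorem \ref{t:0}.} For fixed $t$, $R^{(x)}$ is a bounded analytic function of $s$ in the upper half-plane. Its value at $s=it$ is $\det(1+2itK_x)^{-1}$. Hence
\[
\E\chi\det(1+2itK_x)^{-1}=\frac1\pi\int\frac{t\,F_1(s+it)}{s^2+t^2}\,ds .
\]
Cut off the Poisson kernel at a small power of $W$ and apply Lemma \ref{l:pde}. For $\varphi$ supported in $[W^{-c},W^c]$ this gives
\begin{equation}\label{char}
\Big|\int\big(\E\det(1+irK_x)^{-1}-e^{-imr}\big)\varphi(r)\,dr\Big|\le CW^{-c}\|\varphi\|_{C^k}.
\end{equation}

Let $0<\epsilon\le1/W$. With $\Delta_x$ from (\ref{schur}),
\[
\E_x\frac1{\Delta_x+i\epsilon}=-i\int_0^\infty e^{iEr}u(r)\,dr=:I(\infty),\qquad u(r)=\frac{e^{-\epsilon r-J_{xx}r^2/2}}{\det(1+irK_x)} .
\]
Let $I(\ell)$ be the same integral with a smooth cutoff $\varphi_0(r/\ell)$, where $\varphi_0=1$ on $[0,1]$ and $\varphi_0=0$ on $[2,\infty)$. For $\ell\ge2$, Lemma \ref{l:row}(i) gives
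\[
|I(\ell)|\le C\E_x\min(\ell,1/|\Delta_x|)\le C(1+d_x^{-1}\log\ell).
\]
The eigenvalues $k_j$ of $K_x$ satisfy $\sum_j|k_j|^{3/4}\le X_x$, by the triangle inequality for the Schatten quasi-norm. Hence $|u^{(j)}(r)|\le C(1+X_x)^jr^{-j/4}$ for $r\ge1$ and $j\le8$. Eight integrations by parts give $|I(\infty)-I(\ell)|\le C(1+X_x)^8/\ell$. Consequently
\begin{equation}\label{I}
|I(\infty)|\le C(1+d_x^{-1})\log(2+X_x).
\end{equation}

Now let $T_1$ be a sufficiently small power of $W$. By Theorem \ref{t:3} and (\ref{YS}), outside a rare event $\sum_jT_1k_j^2/(1+T_1^2k_j^2)\ge\nu/2$. Concavity of the logarithm then gives $|u(r)|\le(1+r^2/T_1^2)^{-\nu T_1/4}$, so $|I(\infty)-I(T_1)|\le1/T_1$. The rare event contributes at most $CW^{-c}$ to $\E|I(\infty)-I(T_1)|$. This follows from (\ref{I}) and H\"older's inequality, since $\E d_x^{-2}\le C\E q_x\le C$ and $\E X_x\le CD^4$.

We compute $\E I(T_1)$ from (\ref{char}), after removing the region $r\lesssim1/T_1$. Up to an error $CW^{-c}$ it equals $-i\int_0^\infty e^{i(E-m)r}dr=m$. Thus
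\begin{equation}\label{fin}
|\E(\Delta_x+i\epsilon)^{-1}-g_{sc}(E+i0)|\le CW^{-c},\qquad0<\epsilon\le1/W .
\end{equation}

It remains to pass to $\bar g_n$. Put $f_\epsilon(z)=\E(1/(z-H)^{-1}_{xx}+i\epsilon)^{-1}$. The function $(f_\epsilon-i)^{-1}-(g_{sc}-i)^{-1}$ is analytic and bounded by $2$ in the upper half-plane. By (\ref{fin}) its boundary values on $[E-\kappa/2,E+\kappa/2]$ are at most $CW^{-c}$. The Poisson formula bounds it by $CW^{-c}+C\varepsilon$ at $E+i\varepsilon$. Letting $\epsilon\to0$, we get
\[
|\bar g_n(E+i\varepsilon)-g_{sc}(E+i\varepsilon)|\le CW^{-c},\qquad0<\varepsilon\le W^{-1/6}.
\]
For larger $\varepsilon$ use (\ref{meso}). Choosing $c_0$ small and $W_0$ large finishes the proof. $\square$

\section{Proof of Proposition \ref{p:det}}\label{s:6}
In this section all vertices are deterministic. Let $\mathcal N(\epsilon)$ be the number of eigenvalues of $1-S$ in $(0,\epsilon]$. We shall prove that for $\epsilon$ below an absolute constant
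\begin{equation}\label{N}
\E\mathcal N(\epsilon)\le CD^4n\epsilon^c .
\end{equation}
This implies the proposition. Indeed, for $|\lambda|<1$ and $\epsilon_0\le1/2$,
\[
-\log(1-\lambda)\le\lambda+C\lambda^2\log(1/\epsilon_0)+\log_+\frac{\epsilon_0}{1-\lambda}.
\]
We have $\Tr S\le W^{-1}\sum_aq_a$ and $\Tr S^2\le W^{-1}(q,Jq)\le W^{-1}\sum_aq_a$. The last term, summed over the eigenvalues, is $\int_0^{\epsilon_0}\mathcal N(\epsilon)\,d\epsilon/\epsilon$. It remains to take for $\epsilon_0$ a large negative power of $D$.

To prove (\ref{N}), we show that small eigenvalues of $1-S$ produce approximate eigenvectors of $H$ with small support, and that these are unlikely. Define $\delta$ and $s$ by $s=\delta^{56}$, $\epsilon=s^{20}$, and put $\mathcal W_a=\{b\ne a:J_{ab}\le s\}$. Call a vertex $a$ \emph{good} if
\begin{itemize}
\item[(a)] $|(E+i\delta^3-H)^{-1}_{aa}|\le1/\delta$;
\item[(b)] $q_b\ge s^4$ for $b=a$ and for all $b$ with $J_{ab}>s$;
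\item[(c)] $\|h_a\|+|\phi_a|\le1/\delta$ and $\|1_{\mathcal W_a}h_a\|\le\delta^7$;
\item[(d)] $|h_a^*1_{\mathcal W_a}\psi|\le\delta^{-1}\|1_{\mathcal W_a}\psi\|_a+\delta^7|\psi_a|$.
\end{itemize}
Each vertex is bad with probability at most $CD^4\delta^{3/4}$. For (a) and (b) this follows from Lemma \ref{l:row}(iii), as (b) involves at most $1+1/s$ vertices. For (c) use $\sum_{b\in\mathcal W_a}J_{ab}\le Ds^{3/4}$. For (d) write
\[
h_a^*1_{\mathcal W_a}\psi=h_a^*1_{\mathcal W_a}\psi^{(a)}+\psi_a\gamma^*1_{\mathcal W_a}K_a\gamma .
\]
The first term is conditionally Gaussian, with standard deviation
\[
\|1_{\mathcal W_a}\psi^{(a)}\|_a\le\|1_{\mathcal W_a}\psi\|_a+|\psi_a|\|1_{\mathcal W_a}K_a\gamma\|.
\]
By Lemma \ref{l:row}(iii), the moments of order $3/4$ of $\|1_{\mathcal W_a}K_a\gamma\|$ and $|\gamma^*1_{\mathcal W_a}K_a\gamma|$ are at most $CD^4s^{1/8}$. So both are below $\delta^8/2$ with probability at least $1-CD^4\delta$, which gives (d).

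For a set $U$ put $\tau_a^U=1+\sum_{b\notin U}J_{ab}p_b$.

\begin{lemma}\label{l:trap}
Let $\delta$ be below an absolute constant. If $x\in U$, $|U|\le2/\delta$ and
\begin{equation}\label{cut}
\sum_{a\in U}p_a\tau_a^U\le16\epsilon\delta^{-3}p_x\tau_x,
\end{equation}
then $U$ contains a bad vertex.
\end{lemma}

Assume the lemma for the moment. The matrix $P$ is self-adjoint with respect to the weights $p_a\tau_a$, and the quadratic form of $1-P$ is
\[
\tfrac12\sum_{a,b}J_{ab}p_ap_b(f_a-f_b)^2+\sum_ap_af_a^2 .
\]
The matrix $\Pi=\epsilon(1-P+\epsilon)^{-1}$ has non-negative entries and row sums at most one, and $\mathcal N(\epsilon)\le2\Tr\Pi$. The function $f^x_a=\Pi_{ax}/\Pi_{xx}$ takes values in $[0,1]$ and equals $1$ at $x$. The form evaluated at $f^x$ is at most $\epsilon p_x\tau_x/\Pi_{xx}$. Also $\sum_x\Pi_{xx}\|f^x\|_1\le n$. So the vertices with $\Pi_{xx}<\delta$ or $\|f^x\|_1>1/\delta$ contribute at most $2\delta n$ to $\Tr\Pi$.

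For any other $x$, at most $2/\delta$ values of $f^x$ lie in $[1/2,1]$. Hence this interval contains a gap of length $\delta/4$ free of such values. The set $U$ of vertices above the gap satisfies (\ref{cut}). By the lemma it contains a bad vertex $a$, and $\Pi_{xx}\le2\Pi_{ax}$. Summing over $x$, we obtain
\[
\Tr\Pi\le2\delta n+2\,\#\{\text{bad vertices}\}.
\]
This proves (\ref{N}). $\square$

\medskip
\textit{Proof of Lemma \ref{l:trap}.} Suppose that all vertices of $U$ are good, and let $p_*=\max_Up_a$. By (\ref{cut}), $\tau_x^U\le\tau_x/2$, so $\tau_x\le2p_*$. For $a\in U$, condition (b) gives $p_a\ge s^4\tau_a^U$. Then (\ref{cut}) yields $\tau_a^U\le s^7p_*$. In particular
\[
1\le s^7p_*,\qquad \sum_{b\notin U,\ J_{ab}>s}p_b\le s^6p_* .
\]
If the last sum is non-empty, then $p_b\ge s^4J_{ab}p_a\ge s^5p_a$ for its terms, so $p_a\le sp_*$.

Put $f=1_U\psi$ and $r=(E-H)f$. By (c),
\[
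\|1_{U^c}r\|\le\sum_{a\in U}|\psi_a|\|1_{U^c}h_a\|\le2\delta^6\sqrt{p_*}.
\]
For $a\in U$ we have
\[
r_a=\phi_a+h_a^*1_{U^c\setminus\mathcal W_a}\psi+h_a^*1_{\mathcal W_a}\psi-h_a^*1_{\mathcal W_a}f .
\]
Here $\|f\|^2\le2p_*/\delta$ and $\|1_{\mathcal W_a}\psi\|_a^2\le s^7p_*+s\|f\|^2$. So (c) and (d) give $|r_a|\le2\delta^{13/2}\sqrt{p_*}$. Altogether $\|r\|\le5\delta^6\sqrt{p_*}$.

Finally, $f=(E+i\delta^3-H)^{-1}(r+i\delta^3f)$. By (a) and the resolvent identity, the rows of this resolvent with indices in $U$ have norm at most $\delta^{-2}$. At a vertex where $p_a=p_*$ we get
\[
\sqrt{p_*}\le\delta^{-2}(\|r\|+\delta^3\|f\|)\le(5\delta^4+\sqrt{2\delta})\sqrt{p_*},
\]
which is impossible for small $\delta$. $\square$

\begin{thebibliography}{99}
\bibitem{AW} M. Aizenman, S. Warzel, On the ubiquity of the Cauchy distribution in spectral problems, Probab. Theory Related Fields 163 (2015).
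\bibitem{BS} \'A. Backhausz, B. Szegedy, On the almost eigenvectors of random regular graphs, Ann. Probab. 47 (2019).
\bibitem{BBH} A. Bandeira, M. Boedihardjo, R. van Handel, Matrix concentration inequalities and free probability, Invent. Math. 234 (2023); arXiv:2108.06312.
\bibitem{BMP} L. Bogachev, S. Molchanov, L. Pastur, On the level density of random band matrices, Mat. Zametki 50 (1991).
\bibitem{BH} P. Bourgade, J. Huang, Loop equations characterize random matrix statistics, arXiv:2607.07617.
\bibitem{CW} A. Carbery, J. Wright, Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\mathbb R^n$, Math. Res. Lett. 8 (2001).
\bibitem{DL} M. Disertori, M. Lager, Density of states for random band matrices in two dimensions, Ann. Henri Poincar\'e 18 (2017).
\bibitem{DLS} M. Disertori, M. Lohmann, S. Sodin, The density of states of 1D random band matrices via a supersymmetric transfer operator, J. Spectr. Theory 11 (2021); arXiv:1810.13150.
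\bibitem{DPS} M. Disertori, H. Pinson, T. Spencer, Density of states for random band matrices, Comm. Math. Phys. 232 (2002).
\bibitem{DSZ} M. Disertori, T. Spencer, M. Zirnbauer, Quasi-diffusion in a 3D supersymmetric hyperbolic sigma model, Comm. Math. Phys. 300 (2010).
\bibitem{EM} A. El Alaoui, A. Montanari, An information-theoretic view of stochastic localization, arXiv:2109.00709.
\bibitem{El} R. Eldan, Taming correlations through entropy-efficient measure decompositions with applications to mean-field approximation, Probab. Theory Related Fields 176 (2020).
\bibitem{EKYY} L. Erd\H{o}s, A. Knowles, H.-T. Yau, J. Yin, The local semicircle law for a general class of random matrices, Electron. J. Probab. 18 (2013).
\bibitem{ER} L. Erd\H{o}s, V. Riabov, The zigzag strategy for random band matrices, preprint (2025).
\bibitem{FZ} J. Fan, G. Zou, Poisson statistics of one-dimensional random band matrices, arXiv:2609.23389.
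\bibitem{FHS} R. Froese, D. Hasler, W. Spitzer, Absolutely continuous spectrum for the Anderson model on a tree: a geometric proof of Klein's theorem, Comm. Math. Phys. 269 (2007).
\bibitem{GR} P. Ghosal, G. Remy, Quantum unique ergodicity and the critical crossover for 1-d Gaussian band matrices, arXiv:2611.15085.
\bibitem{MS} A. Maltsev, B. Schlein, Average density of states for Hermitian Wigner matrices, arXiv:1011.5594.
\bibitem{PSSS} R. Peled, J. Schenker, M. Shamis, S. Sodin, On the Wegner orbital model, arXiv:1608.02922.
\bibitem{SS} M. Shcherbina, T. Shcherbina, Transfer matrix approach to 1d random band matrices: density of states, J. Stat. Phys. 164 (2016); arXiv:1603.08476.
\bibitem{SZ} T. Spencer, M. Zirnbauer, Spontaneous symmetry breaking of a hyperbolic sigma model in three dimensions, Comm. Math. Phys. 252 (2004).
\bibitem{YY} H.-T. Yau, J. Yin, Delocalization of one-dimensional random band matrices, preprint (2025).
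\end{thebibliography}

\end{document}
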